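\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\bn}{\mathbf n}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bR}{\mathbf R}

\title[First gradient catastrophes for 1D Euler]{A complete classification of first gradient catastrophes\\ for 1D Euler}
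\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the first singularities of the 1D Euler equations with non-constant entropy, for all smooth, periodic, non-vacuous data that blow up. We assume neither smallness nor closeness to a simple wave. At a singular point each Riemann variable is Lipschitz, or has a $C^{0,\frac1{2n+1}}$ cusp, or is not H\"older continuous, and the last option does not occur for analytic data. Every finite configuration of cusps is attained, on a submanifold of data whose codimension we compute. For a single cusp this is a submanifold of codimension $2n-2$ in $C^{2n+1}$, and we determine its closure. It follows that a single $C^{0,\frac13}$ cusp is generic, and that the limit $n\to\infty$ of the hierarchy consists exactly of the data with a non-H\"older first singularity. This limit contains jump discontinuities, and we identify all Riemann data that arise in this way.
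\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth compression wave in a gas steepens until its gradient becomes infinite. The state of the gas at that instant, the \emph{pre-shock}, is the Cauchy datum from which a shock develops, so one would like to know which pre-shocks are possible and how stable each of them is. Neal, Shkoller, and Vicol~\cite{NSV} constructed an infinite hierarchy of them. For each $n\ge1$ they found, in a small $W^{2n+2,\infty}$ neighborhood of a particular simple wave, a Lipschitz manifold of codimension $2n-2$ of data that form a $C^{0,\frac1{2n+1}}$ cusp.

Their theorem is perturbative, and it leaves three questions open. Which other first singularities can smooth data form? What is the structure of the set of \emph{all} data that form a given singularity? What happens as $n\to\infty$, where the cusps formally tend to Riemann data? In this paper we answer these questions for arbitrary smooth periodic data.

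\subsection{The 1D Euler equations}
We consider an ideal gas with velocity $u$, density $\rho>0$, specific entropy $S$, and pressure $p=\frac1\gamma\rho^\gamma e^S$, where $\gamma>1$. As in~\cite{NSV}, let $\alpha=\frac{\gamma-1}2$ and $\sigma=\frac1\alpha e^{S/2}\rho^\alpha$, so that $\alpha\sigma$ is the sound speed. Classical solutions satisfy
\begin{equation}\label{euler}
\p_t\sigma+u\p_y\sigma+\alpha\sigma\p_yu=0,\qquad
\p_tu+u\p_yu+\alpha\sigma\p_y\sigma=\tfrac{\alpha}{2\gamma}\sigma^2\p_yS,\qquad
\p_tS+u\p_yS=0,
\end{equation}
for $y\in\TT=\R/\ZZ$. The Riemann variables are $w=u+\sigma$ and $z=u-\sigma$. For $3\le k\le\infty$, let $\X^k$ be the set of data $V=(u_0,\sigma_0,S_0)\in C^k(\TT)^3$ with $\sigma_0>0$. Let $T_*=T_*(V)$ be the lifespan of the classical solution, and let
\[
\B^k=\{V\in\X^k:T_*(V)<\infty\}.
\]
We omit the superscript when $k=\infty$.

\subsection{Prior results}
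Finite-time breakdown for large data is a classical subject; see~\cite{Lax64,Chen11,CYZ} and the references therein. The following works describe the singularity itself.
\begin{itemize}[leftmargin=*]
\item The stable $C^{0,\frac13}$ cusp was constructed, under non-degeneracy assumptions, in~\cite{Lebaud,Kong,BSV} and many later papers. The $C^{0,\frac15}$ cusp was constructed in~\cite{BI}, and the whole hierarchy in~\cite{NSV}. For scalar laws, degenerate pre-shocks of finite and infinite order are studied in~\cite{YZ}.
\item Anderson, Chaturvedi, and Graham~\cite{ACG} proved that shock formation is stable near simple waves of general strictly hyperbolic systems, and expanded the solution at a non-degenerate pre-shock. They suggest that for typical large data the first singularity is isolated and involves only one wave family.
\item The closest large-data result is due to Chen, Hu, and Shen~\cite{CHS}. For the \emph{isentropic} equations on the line, they show that an open dense set of compressive $C^3$ data form finitely many $C^{0,\frac13}$ cusps, each in one family. Their proof, modeled on~\cite{BC}, uses a semilinear system in characteristic coordinates and Thom's transversality theorem. It does not describe the data outside the generic set.
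\item Typical singularities of multivalued solutions of $2\times2$ systems were classified by Rakhimov~\cite{Rak}. Hierarchies of catastrophes have been studied by hodograph methods, for example in~\cite{KO}.
\end{itemize}

\subsection{Main results}
We will see that for $V\in\B^k$ the solution converges in $L^1(\TT)$, as $t\to T_*$, to a function of bounded variation. This function is the pre-shock. A point $y_*$ is \emph{singular} if $\p_y(u,\sigma)$ is unbounded in every neighborhood of $(y_*,T_*)$ in $\TT\times[0,T_*)$. Suppose that the pre-shock is continuous at $y_*$, and let $w_*=w(y_*,T_*)$. We say that $w$ has
\begin{itemize}[leftmargin=*]
\item \emph{order $0$} at $y_*$ if $\p_yw$ is bounded near $(y_*,T_*)$;
\item \emph{order $n\ge1$} if, for some $\mathsf b>0$,
\begin{equation}\label{cusp}
w(y,T_*)=w_*-\mathsf b\,(y-y_*)^{\frac1{2n+1}}+o\big(|y-y_*|^{\frac1{2n+1}}\big)\qquad\text{as }y\to y_*;
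\end{equation}
\item \emph{order $\infty$} if $|w(y,T_*)-w_*|\,|y-y_*|^{-\theta}\to\infty$ as $y\to y_*$, for every $\theta>0$.
\end{itemize}
The order of $z$ is defined in the same way. The \emph{type} of $y_*$ is the pair $(n^+,n^-)$ of the orders of $w$ and $z$.

A \emph{configuration} is a non-empty unordered list $\bn=\{(n_i^+,n_i^-)\}_{i=1}^J$ of pairs of non-negative integers, none equal to $(0,0)$. Set
\begin{equation}\label{codim}
N(\bn)=\max_{i,\pm}n_i^\pm,\qquad d(\bn)=\sum_{i=1}^J\big(2n_i^++2n_i^--1\big)-1 .
\end{equation}
Let $\M^k_\bn$ be the set of all $V\in\B^k$ whose pre-shock is continuous and has exactly $J$ singular points, with the types listed in $\bn$. For smooth data we also write
\[
\M_n=\M_{\{(n,0)\}}\cup\M_{\{(0,n)\}},\qquad \M_\infty=\B\setminus\textstyle\bigcup_\bn\M_\bn .
\]
We put $N(V)=N(\bn)$ on $\M_\bn$, and $N(V)=\infty$ on $\M_\infty$. The full statement of our result is Theorem~\ref{thm:main}. Here is a shorter version.

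\begin{theorem}[\bf Classification of first singularities, abbreviated]\label{thm:short}
Let $\gamma>1$.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item Let $V\in\B$. At every continuity point of the pre-shock, both $w$ and $z$ have an order in $\{0,1,\dots,\infty\}$. At every other point, the left and right states satisfy
\begin{equation}\label{jump}
S_L=S_R,\qquad w_L\ge w_R>z_L\ge z_R .
\end{equation}
If $V$ is real analytic, then $V\in\M_\bn$ for some configuration $\bn$.
\item For every $\bn$ and every finite $k\ge2N(\bn)+1$, the set $\M^k_\bn$ is a non-empty embedded submanifold of $C^k(\TT)^3$, of class $C^{k-2N(\bn)}$ and codimension $d(\bn)$. The set $\M_\infty$ has infinite codimension.
\item With closures taken in $C^\infty$, we have $\B\cap\overline{\M_n}=\{V\in\B:N(V)\ge n\}$. In particular $\M_1$ is open and dense in $\B$, and $\M_\infty=\B\cap\bigcap_n\overline{\M_n}$.
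\end{enumerate}
\end{theorem}

We add some comments.
\begin{enumerate}[leftmargin=*]
\item For a single cusp, $d(\{(n,0)\})=2n-2$. The simple wave of~\cite{NSV} is one point of $\M^{2n+1}_{\{(n,0)\}}$. Our manifold is global and $C^1$, and it requires only $C^{2n+1}$ data. This cannot be lowered to $C^{2n,\theta}$ with $\theta<1$; see \S\ref{sec:burgers}. The transversal directions are smooth, so the manifold also meets $W^{2n+2,\infty}$ in a $C^1$ submanifold of the same codimension. For the finer expansions see Remark~\ref{rem:fine}. Unlike~\cite{NSV}, we do not track how constants depend on $n$.
\item The hierarchy of~\cite{NSV} is not exhaustive. Both acoustic families may focus at the same point, with unrelated exponents. A single point of type $(n^+,n^-)$, with $n^\pm\ge1$, has codimension $2n^++2n^--2$.
\item The density of $\M_1$ extends the generic result of~\cite{CHS} to non-constant entropy, in the periodic setting, and reduces the number of singular points to one. It confirms the suggestion of~\cite{ACG} for the Euler system.
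\item The hypothesis $T_*<\infty$ cannot be dropped, since with non-constant entropy there are non-trivial smooth time-periodic solutions~\cite{TY}. We do not decide which data blow up, and we do not continue the solution past $T_*$.
\end{enumerate}

\begin{remark}[\bf Riemann data]
Remark~1.2 of~\cite{NSV} asks for a connection between the limit $n\to\infty$ and the Riemann problem. We show that any two distinct states satisfying \eqref{jump} are the two sides of a jump in the pre-shock of some $V\in\B$. By (c), this $V$ is the $C^\infty$ limit of data $V_n\in\M_n$, and the $C^{0,\frac1{2n+1}}$ pre-shocks of $V_n$ converge in $L^1$ to the discontinuous pre-shock of $V$. By (a), no other jump is produced by a limit of this kind in $\B$.
\end{remark}

\subsection{Outline and new ideas}
\begin{itemize}[leftmargin=*]
\item In \S\ref{sec:coords} we label each point by the \emph{two} acoustic characteristics through it. This device is classical~\cite{CF}, and is used in~\cite{Kong,Rak,CHS}. With the particle label as an unknown, the full Euler system becomes a semilinear wave system for two functions.
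\item In \S\ref{sec:initial} and \S\ref{sec:higher} we bound its solution for large data, and extend it smoothly past $t=T_*$.
\item In \S\ref{sec:structure} we classify the pre-shock. Where both families focus, $\{t=T_*\}$ need not be a smooth curve in these coordinates. Lemma~\ref{lem:rect} transfers the question to a characteristic, where Taylor's theorem applies.
\item In \S\ref{sec:stab} we compute the response of the solution to a concentrated perturbation of the data. A Wronskian identity shows that this response is non-zero at every focusing point. This takes the place of smallness in the implicit function argument of \S\ref{sec:manifolds}.
\item In \S\ref{sec:infinite} we use the same perturbations to turn any infinitely degenerate singularity into a single cusp of prescribed order.
\end{itemize}

\subsection{Notation}
We write $A\les B$ or $A=\OO(B)$ for $|A|\le CB$, and $A\asymp B$ for two-sided bounds between positive quantities. Functions on $\TT$ are lifted to $\R$. A function is \emph{flat} at a point if it vanishes there to infinite order. The reflection $(y,u)\mapsto(-y,-u)$ exchanges the two acoustic families, so we often treat only one of them.

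\section{Intuition from the Burgers equation}\label{sec:burgers}

If $S_0$ and $z_0$ are constant, then $w$ solves a Burgers equation, whose characteristics $\eta(x,t)$ satisfy $\eta_x=1+\frac{1+\alpha}2tw_0'(x)$. The singular points come from the global minima of $w_0'$. If $w_0'-\min w_0'$ vanishes to order $2n$ at a minimum $x_*$, then $y-y_*$ is asymptotic to a positive multiple of $(x-x_*)^{2n+1}$ at time $T_*$, which gives \eqref{cusp}. Such a minimum imposes $2n-2$ conditions, and each tie between two minima imposes one more. This explains \eqref{codim} when only one family is present. An isolated flat minimum gives order $\infty$, and an interval of minima gives a jump. Subtracting a small bump from $w_0'$ turns either of these into a unique minimum of any even order.

The datum given near its minimum by $w_0'(x)=-1+x^{2n}+\delta|x|^{2n-1+\theta}$, with $0<\theta<1$, is a $C^{2n,\theta}$-small perturbation of the one with $\delta=0$, and has the same $2n$-jet at $x=0$. For $\delta>0$ its cusp has exponent $\frac1{2n+\theta}$. So in $C^{2n,\theta}$ the above $2n-2$ conditions no longer determine the cusp, and even the $C^{0,\frac13}$ cusp is unstable in $C^{2,\theta}$.

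For the Euler system there is no formula for the time at which a characteristic focuses. It depends non-locally on the data, and the two families interact up to $T_*$. We show that the picture above nevertheless persists.

\section{Acoustic coordinates and a blowup criterion}\label{sec:coords}

\subsection{Local theory}
We use the following standard facts; see~\cite[Ch.~IV]{Hor} and~\cite[Ch.~2]{Majda}. For $V\in\X^k$ there is a unique $C^k$ solution on $\TT\times[0,T_*)$, and $T_*$ does not depend on $k$. If $T_*<\infty$, then one of $u,\sigma,\sigma^{-1},\p_y(u,\sigma,S)$ is unbounded. If $T<T_*(V)$, then the solutions with data near $V$ in $C^3$ exist up to time $T$, and depend continuously on the data in $C^1(\TT\times[0,T])$.

\subsection{Lagrangian form}
Label each particle by its initial position $\xi$. Then $S=S_0(\xi)$ and $\p_\xi y=\rho_0/\rho$. Define
\[
m(\xi)=e^{S_0/(2\gamma)},\qquad \ell(\xi)=\rho_0m,\qquad q=\frac\sigma m,\qquad \beta=\frac{1+\alpha}\alpha,\qquad c(q)=(\alpha q)^\beta,\qquad v=\frac c\ell .
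\]
Then $\rho=(\alpha q)^{1/\alpha}m^{-2}$ and $v=\alpha\sigma\rho/\rho_0$. In the variables $(\xi,t)$, the system \eqref{euler} reads
\begin{equation}\label{lagr}
u_t+vm\,q_\xi=0,\qquad m\,q_t+v\,u_\xi=0 .
\end{equation}

\subsection{The semilinear system}
Through each point $(\xi,t)$ with $t<T_*$ pass a forward characteristic $d\xi/dt=v$ and a backward characteristic $d\xi/dt=-v$. Let $a\le b$ be their starting points. The two curves are transversal and meet only once, so $(\xi,t)\mapsto(a,b)$ is a $C^k$ diffeomorphism from $\R\times[0,T_*)$ onto a set $\Omega=\Omega(V)\subset\{a\le b\}$. The line $t=0$ becomes the diagonal. The set $\Omega$ is a \emph{past set}: together with each $P=(a,b)$ it contains the triangle
\[
\Delta(P)=\{(a',b'):a\le a'\le b'\le b\}.
\]
Everything is equivariant under $(a,b)\mapsto(a+1,b+1)$. We count points, and speak of compactness, modulo this translation.

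In $\Omega$ we have $t_a<0<t_b$, and \eqref{lagr} is equivalent to
\begin{equation}\label{char}
\ell\xi_a=-ct_a,\qquad u_a=mq_a,\qquad \ell\xi_b=ct_b,\qquad u_b=-mq_b .
\end{equation}
Eliminating $t$ and $u$ gives a closed system for $U=(\xi,q)$:
\begin{equation}\label{wave}
\xi_{ab}=-\frac{\ell'}\ell\,\xi_a\xi_b+\frac\beta{2q}\,(q_a\xi_b+q_b\xi_a),\qquad
q_{ab}=-\frac{m'}{2m}\,(\xi_aq_b+\xi_bq_a).
\end{equation}
On the diagonal,
\begin{equation}\label{data}
\xi=a,\qquad q=q_0,\qquad \xi_a=\xi_b=\tfrac12,\qquad q_a=\tfrac12(q_0'+u_0'/m),\qquad q_b=\tfrac12(q_0'-u_0'/m).
\end{equation}
Conversely, suppose \eqref{wave} holds on a past set. Then the forms
\[
dt=\tfrac\ell c(\xi_b\,db-\xi_a\,da),\qquad du=m(q_a\,da-q_b\,db),\qquad dy=(u-\alpha\sigma)t_a\,da+(u+\alpha\sigma)t_b\,db
\]
are closed. Together with the values on the diagonal, they define $t$, $u$ and $y$ on that set.

Eliminating $\xi$ from \eqref{char} gives
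\begin{equation}\label{teq}
2c\,t_{ab}+c_at_b+c_bt_a=0 .
\end{equation}
The spacing of the two families is measured by $\mu=-\sqrt c\,t_a=\ell\xi_a/\sqrt c$ and $\nu=\sqrt c\,t_b=\ell\xi_b/\sqrt c$. By \eqref{teq},
\begin{equation}\label{munu}
\mu_b=f\,t_b,\qquad \nu_a=g\,t_a,\qquad\text{where}\quad f=(\sqrt c)_a,\quad g=-(\sqrt c)_b .
\end{equation}
Thus $f$ is the time derivative of $\mu$ along a forward characteristic. At fixed time we have $d\xi=2\xi_a\,da=2\xi_b\,db$, and
\begin{equation}\label{grad}
u_\xi+mq_\xi=mq_a/\xi_a,\qquad u_\xi-mq_\xi=-mq_b/\xi_b .
\end{equation}

\section{Initial estimates along the acoustic characteristics}\label{sec:initial}

Fix $K,T>0$, and let $V\in\X^3$ satisfy $\|V\|_{C^2}+\|\sigma_0^{-1}\|_{C^0}\le K$. The estimates of this section hold for $t<\min(T,T_*)$, with constants that depend only on $K$, $T$ and $\gamma$.

Upper bounds on the state were proved in~\cite{CYZ} for entropy of finite total variation. We use the energy flux instead, which suits periodic data. The lower bound on the density follows the method of~\cite{Chen17}.

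\begin{proposition}\label{prop:C0}
We have $|u|+q+q^{-1}+(b-a)\les1$.
\end{proposition}

\begin{proof}
Let $E=\frac12u^2+\frac\alpha{2\gamma}\sigma^2$. By conservation of energy, the form $\rho_0E\,d\xi-pu\,dt$ is closed. On a characteristic it equals $\rho_0(E\mp\frac\alpha\gamma u\sigma)\,d\xi$, and $E\mp\frac\alpha\gamma u\sigma\asymp u^2+\sigma^2$ because $\alpha<\gamma$. Integrate over the boundary of the characteristic triangle with base $[a,b]$ and apex $(\xi,t)$. This gives
\begin{equation}\label{flux}
\int_{\text{two sides}}(u^2+\sigma^2)\,|d\xi|\les b-a .
\end{equation}
One side has $\xi$-length at least $\frac12(b-a)$. By \eqref{flux}, on at least half of that length we have $\sigma\les1$, and hence $v\les1$. Therefore $t=\int|d\xi|/v\gtrsim b-a$. Along the forward side $dw=qm'\,d\xi$, and along the backward side $dz=-qm'\,d\xi$. So \eqref{flux} and the Cauchy--Schwarz inequality bound $w$ and $z$ at the apex. Thus $|u|+q\les1$.

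For the lower bound, let $\p_X=\ell^{-1}\p_\xi$, $A=u_X+mq_X$ and $B=u_X-mq_X$. Differentiating \eqref{lagr} gives
\[
(\p_t+c\p_X)A=-\frac{\beta c}{2\sigma}A(A-B)+\frac{cm_X}{2m}(A+B),\qquad
(\p_t-c\p_X)B=-\frac{\beta c}{2\sigma}B(B-A)-\frac{cm_X}{2m}(A+B).
\]
Suppose that at some time $\max_\xi\max(A,B)$ is attained by $A$, and exceeds $\sup\sigma|m_X|/(\beta m)$. At the maximum point, $|A+B|\le2A+(A-B)$, so $\p_tA\le c|m_X|m^{-1}A\les A$. The same holds with $B$ in place of $A$. Hence $A,B\le C$. Finally $\p_t(\rho^{-1})=\frac m2(A+B)\le C$, so $q\gtrsim1$.
\end{proof}

The next proof uses a linear form of the decoupled Riccati equations of~\cite{Lax64,Chen11}.

\begin{proposition}\label{prop:C1}
We have $|\nabla\xi|+|\nabla q|\les1$, where $\nabla=(\p_a,\p_b)$. Moreover there is $\delta_0\gtrsim1$ such that
\begin{equation}\label{compress}
\mu\le\delta_0\ \Longrightarrow\ f\le-\delta_0,\qquad\qquad \nu\le\delta_0\ \Longrightarrow\ g\le-\delta_0 .
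\end{equation}
If $T_*\le T$, then $\inf_\Omega\min(\mu,\nu)=0$, and
\begin{equation}\label{lower}
\mu,\ \nu\gtrsim T_*-t\qquad\text{in }\Omega .
\end{equation}
\end{proposition}

\begin{proof}
Let $G(\xi,q)=\frac{m'}{2\ell\sqrt m}\int_0^q\sqrt{c(q')}\,dq'$. By \eqref{wave}, $(\sqrt m\,q_a)_b=-G_qq_b\,\mu$. So $\psi=\sqrt m\,q_a+G\mu$ satisfies
\[
\mu_b=f\,t_b,\qquad \psi_b=(vG_\xi\,\mu+Gf)\,t_b,\qquad f=\frac{\beta\sqrt c}{2q\sqrt m}\,(\psi-G\mu).
\]
Along a forward characteristic this is a linear ODE in time for $(\mu,\psi)$, with bounded coefficients. Initially $\mu\asymp1$ and $|\psi|\les1$, so $|\mu|+|\psi|\asymp1$. This bounds $\xi_a$ and $q_a$. It also lets us choose $\delta_0$ so that $\mu>\delta_0$ initially and $|f|\ge\delta_0$ whenever $\mu\le\delta_0$. When $\mu$ first reaches $\delta_0$ we must have $f\le-\delta_0$, and by continuity this persists. This proves \eqref{compress}. Since $\mu$ stays positive until $T_*$, \eqref{lower} follows. If $\mu$ and $\nu$ were bounded below, then \eqref{grad} and $\p_yS=S_0'\rho/\rho_0$ would bound the gradient, contradicting $T_*\le T$.
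\end{proof}

\begin{corollary}\label{cor:cont}
The set $\B^k$ is open, and $T_*$ is continuous on it. The pre-shock exists, has bounded variation, and depends continuously on $V\in\B^k$ in $L^1(\TT)$.
\end{corollary}

\begin{proof}
Lower semicontinuity of $T_*$ is part of the local theory. Let $V_0\in\B^k$, $T=T_*(V_0)+1$ and $0<\eps<\delta_0$. At some time before $T_*(V_0)$ we have, say, $\mu<\eps$ at some point. The same holds for all nearby $V$. Then \eqref{compress} gives $T_*(V)\le T_*(V_0)+\eps/\delta_0$.

By \eqref{grad}, $\int|u_\xi+mq_\xi|\,d\xi=\int2|mq_a|\,da\les1$ over a period, and similarly for the other family. So $\p_y(u,\sigma,S)$ is bounded in $L^1(\TT)$, uniformly for $t<T_*(V)$ and $V$ near $V_0$. By \eqref{euler}, so is $\p_t(u,\sigma,S)$. The remaining claims follow from this and from continuous dependence before $T_*$.
\end{proof}

\section{Higher order estimates}\label{sec:higher}

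Since \eqref{wave} is semilinear, the bounds above control all derivatives. They also allow us to continue $U$ beyond $\Omega$.

\begin{proposition}\label{prop:ext}
Let $V_0\in\B^k$ with $k<\infty$. There is a strip $\mathcal S=\{0\le b-a\le L\}$, and for each $V$ near $V_0$ a function $U[V]\in C^k(\mathcal S)$, with the following properties.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item $\overline{\Omega(V)}\subset\mathcal S$, and $U[V]=(\xi,q)$ on $\Omega(V)$.
\item There is a closed past set $\D$, which is a neighborhood of $\overline{\Omega(V_0)}$ in $\mathcal S$, on which every $U[V]$ solves \eqref{wave}. In particular $t[V]$ and $u[V]$ are defined on $\D$.
\item For $0\le r\le k-1$, the maps $V\mapsto U[V]\in C^{k-r}(\mathcal S)$ and $V\mapsto(t,u)[V]\in C^{k-r}(\D)$ are of class $C^r$. For $P$ in the interior of $\D$, the $(k-r)$-jet of $t[V]$ at $P$ is a $C^r$ function of $(V,P)$.
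\item If $V_0$ is analytic, then $U[V_0]$ is analytic near each point of $\overline{\Omega(V_0)}$ off the diagonal.
\end{enumerate}
The construction does not depend on $k$.
\end{proposition}

\begin{proof}
Apply \S\ref{sec:initial} with $T=T_*(V_0)+1$. For all $V$ near $V_0$, the set $\Omega(V)$ lies in a fixed strip $\{b-a\le L-1\}$, and on it $(q,\nabla U)$ takes values in a fixed compact subset of $(0,\infty)\times\R^4$. Let $\chi\in C_c^\infty((0,\infty)\times\R^4)$ equal $1$ near this compact set. Multiply the right side of \eqref{wave} by $\chi(q,\nabla U)$, and call the result $F_V(U,\nabla U)$. It is globally Lipschitz, and it depends on $V$ only through the periodic $C^{k-1}$ functions $\ell'/\ell$ and $m'/m$. The modified Cauchy problem is
\begin{equation}\label{fixed}
U(P)=U^{\rm lin}_V(P)-\iint_{\Delta(P)}F_V(U,\nabla U),
\end{equation}
where $U_V^{\rm lin}$ solves $U_{ab}=0$ with the data \eqref{data}. The right side is a contraction in $C^1(\mathcal S)$ with the weight $e^{-\lambda(b-a)}$, for large $\lambda$. So there is a unique solution $U[V]$, and uniqueness holds on every past set. This proves (a).

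The derivatives of $U$ of order $j$, for $2\le j\le k$, are determined by linear systems as in Lemma~\ref{lem:lin}. The data, coefficients and sources of these systems depend continuously, in $C^0$, on $V\in C^k$ and on the derivatives of lower order. Hence $U[V]\in C^k$ depends continuously on $V$. For $V=V_0$ the cutoff is inactive near $\overline{\Omega(V_0)}$. So (b) holds when $\D$ is the past of the translate of $\overline{\Omega(V_0)}$ by $(-\delta,\delta)$, with $\delta$ small.

Let $1\le r\le k-1$. Composition $(h,\xi)\mapsto h\circ\xi$ is of class $C^r$ from $C^{k-1}(\TT)\times C^{k-r-1}$ to $C^{k-r-1}$, and the double integral gains one derivative. So the right side of \eqref{fixed} is a $C^r$ function of $(V,U)\in C^k\times C^{k-r}$, with values in $C^{k-r}$. The linearization of \eqref{fixed} in $U$ is invertible by Lemma~\ref{lem:lin}. The implicit function theorem gives the first claim in (c) for $U$, and \eqref{char} then gives it for $(t,u)$.

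Finally, for $P=(a,b)$ with $a<b$, pull \eqref{fixed} back to the fixed triangle $\Delta(0,1)$ by applying $s\mapsto a+s(b-a)$ to both variables. Then $P$ is a parameter in the equation, and the same argument gives the second claim in (c). If $V_0$ is analytic and $P\in\overline{\Omega(V_0)}$, the cutoff is inactive near the solution. The pulled-back equation is then analytic in $(P,U)\in\R^2\times C^1$, and the analytic implicit function theorem gives (d). (This use of a scaling parameter is in the spirit of~\cite{Ang}.)
\end{proof}

From now on, constants may depend on the base datum $V_0$.

\section{The structure of the pre-shock}\label{sec:structure}

\subsection{The boundary curve and jumps}
Let $V\in\B^k$ and $\Gamma=\Gamma(V)=\overline\Omega\setminus\Omega$. On $\Gamma$ we have $t=T_*$. A point of $\Gamma$ at which $\mu\nu=0$ is called \emph{focal}. By Proposition~\ref{prop:C1}, focal points exist, and $q_a<0$ at every zero of $\mu$ on $\Gamma$.

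Let $\eta_+(a)$ and $\eta_-(b)$ be the Eulerian positions, at time $T_*$, of the characteristics starting from $a$ and $b$. These functions are Lipschitz, non-decreasing and onto. The two characteristics cross before $T_*$ exactly when they have changed order at $T_*$, so
\[
\Omega=\{a\le b:\ \eta_-(b)<\eta_+(a)\}.
\]
Hence $\Gamma$ is a Lipschitz curve along which $a$, $b$ and $y=\eta_+(a)=\eta_-(b)$ are non-decreasing. If $\eta_+^{-1}(y_*)=[a_1,a_2]$ and $\eta_-^{-1}(y_*)=[b_1,b_2]$, the part of $\Gamma$ over $y_*$ is
\begin{equation}\label{Lshape}
\big([a_1,a_2]\times\{b_1\}\big)\cup\big(\{a_2\}\times[b_1,b_2]\big).
\end{equation}
If this is a single point $P$, then $(a,b)\to P$ as $(y,t)\to(y_*,T_*)$, by compactness. So the pre-shock is the trace of $(u,\sigma,S)$ on $\Gamma$. Its one-sided limits at $y_*$ are the values at $(a_1,b_1)$ and $(a_2,b_2)$. Since $dt=0$ along $\Gamma$, \eqref{char} gives
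\begin{equation}\label{along}
dy=\frac{2\alpha\sigma}{\sqrt c}\,\mu\,da,\qquad dw=2(mq_a+qm'\xi_a)\,da\qquad\text{along }\Gamma .
\end{equation}

\begin{proposition}\label{prop:jump}
The pre-shock is continuous at $y_*$ if and only if \eqref{Lshape} is a single point. Otherwise its one-sided limits satisfy \eqref{jump}.
\end{proposition}

\begin{proof}
Suppose $a_1<a_2$. On the horizontal segment $t$ is constant, so $\xi_a=0$ and $q_a<0$. Hence $S$ and $z$ are constant on it, while $w_a=2mq_a<0$. In the same way, if $b_1<b_2$, then $S$ and $w$ are constant on the vertical segment and $z$ strictly decreases. At the corner $(a_2,b_1)$ we thus have $(w,z)=(w_R,z_L)$, and there $w-z=2\sigma>0$.
\end{proof}

In particular, if there are finitely many focal points, then the pre-shock is continuous.

\subsection{Orders}
The following lemma compares $\mu$ at a point with $\mu$ on a nearby backward characteristic. It allows $\nu$ to vanish to any order.

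\begin{lemma}\label{lem:rect}
Let $P=(a_0,b_0)$ and $P_1=(a_1,b_1)$ be opposite corners of a rectangle $\mathcal R\subset\D$, and assume $\nu\ge0$ on the side $\{a=a_0\}$. Put
\[
r=|a_1-a_0|,\qquad \Theta=t(P_1)-t(P),\qquad \mathsf A=\Big|\int_{a_0}^{a_1}|\mu(a,b_0)|\,da\Big| .
\]
If $r$ is small, then for some $P_2\in\mathcal R$,
\[
\mu(P_1)=\mu(a_1,b_0)+\big(f(P_2)+\OO(r)\big)\Theta+\OO(\mathsf A).
\]
The constants are uniform for $V$ near $V_0$.
\end{lemma}

\begin{proof}
Let $\Theta_0=t(a_0,b_1)-t(P)$, and let $\mathsf M$ be the maximum of $|\int_{a_0}^{a_1}|\mu(a,b)|\,da|$ over $b$ between $b_0$ and $b_1$. By the second equation in \eqref{munu}, $\nu(a,b)=\nu(a_0,b)+\OO(\mathsf M)$ in $\mathcal R$. Hence
\begin{equation}\label{tb}
t_b(a,b)=(1+\OO(r))\,t_b(a_0,b)+\OO(\mathsf M).
\end{equation}
Since $t_b(a_0,\cdot)\ge0$, the first equation in \eqref{munu} gives $|\mu(a,b)-\mu(a,b_0)|\les|\Theta_0|+\mathsf M$. Integrating in $a$ and absorbing, we get $\mathsf M\les\mathsf A+r|\Theta_0|$. Also $|\Theta-\Theta_0|\les\mathsf M$, so $\Theta_0=(1+\OO(r))\Theta+\OO(\mathsf A)$. Finally, by \eqref{munu} and \eqref{tb},
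\[
\mu(P_1)-\mu(a_1,b_0)=\int_{b_0}^{b_1}f(a_1,b)\,t_b(a_0,b)\,db+\OO(r|\Theta_0|+\mathsf M).
\]
By the mean value theorem the integral equals $f(P_2)\Theta_0$.
\end{proof}

\begin{proposition}\label{prop:order}
Let $V\in\B^k$, let $y_*$ be a continuity point of the pre-shock, and let $P=(a_*,b_*)$ be the point of $\Gamma$ over it. For an integer $n\ge0$ with $2n+1\le k$, the function $w$ has order $n$ at $y_*$ if and only if $t_a(\cdot,b_*)$ vanishes at $a_*$ to order exactly $2n$. If $k=\infty$ and this holds for no $n$, then $t_a(\cdot,b_*)$ is flat at $a_*$, and $w$ has order $\infty$. The same statements hold for $z$ and $t_b(a_*,\cdot)$.
\end{proposition}

\begin{proof}
By \eqref{grad} and \eqref{compress}, $w$ has order $0$ if and only if $\mu(P)>0$. So assume $\mu(P)=0$. We claim that for $P_1=(a_1,b_1)\in\Gamma$ near $P$,
\begin{equation}\label{transfer}
\mu(P_1)=\mu(a_1,b_*)+\OO(\mathsf A),\qquad \mathsf A=\Big|\int_{a_*}^{a_1}|\mu(a,b_*)|\,da\Big| .
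\end{equation}
If $a_1<a_*$, then $\{a_*\}\times[b_1,b_*]\subset\overline\Omega$, and this is Lemma~\ref{lem:rect} with $\Theta=0$. If $a_1>a_*$, then $\{a_1\}\times[b_*,b_1]\subset\overline\Omega$, and \eqref{munu} gives $|\mu(P_1)-\mu(a_1,b_*)|\les T_*-t(a_1,b_*)\les\mathsf A$.

Suppose $\mu(a,b_*)\sim\kappa_0(a-a_*)^j$ with $\kappa_0\ne0$ and $1\le j\le k-1$. By \eqref{transfer}, the same asymptotics hold along $\Gamma$, where $\mu\ge0$. Therefore $j=2n$ is even and $\kappa_0>0$. By \eqref{along}, along $\Gamma$ we have
\[
y-y_*\sim\frac{2\alpha\sigma\kappa_0}{(2n+1)\sqrt c}\,(a-a_*)^{2n+1},\qquad w-w_*\sim2mq_a\,(a-a_*),
\]
with the coefficients evaluated at $P$. As $q_a(P)<0$, this is \eqref{cusp}.

Otherwise $\mu(a,b_*)=o(|a-a_*|^{k-1})$. Then $y-y_*=o(|a-a_*|^k)$ along $\Gamma$, so $|w-w_*|\,|y-y_*|^{-1/k}\to\infty$. This excludes every order $n$ with $2n+1\le k$. If $k=\infty$, the argument applies with each finite $k$.
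\end{proof}

For $V\in\B$, call $P=(a_*,b_*)\in\Gamma$ a \emph{flat point} if $t_a(\cdot,b_*)$ is flat at $a_*$ and $(a_*,b)\in\Omega$ for $a_*\le b<b_*$, or if the reflected statement holds.

\begin{corollary}\label{cor:flat}
A datum $V\in\B$ lies in $\M_\infty$ if and only if its pre-shock has a jump or a point of order $\infty$. In that case it has a flat point. No analytic datum lies in $\M_\infty$.
\end{corollary}

\begin{proof}
Suppose there are no jumps and all orders are finite. By \eqref{transfer} the focal points are isolated, so there are finitely many, and $V\notin\M_\infty$. The converse is clear. A point of order $\infty$ gives a flat point by Proposition~\ref{prop:order}. A jump gives one in the interior of a segment in \eqref{Lshape}. If $V$ is analytic, then $t_a(\cdot,b_*)$ is analytic on $[a_*,b_*)$ and negative near $b_*$. So it is not flat at $a_*$.
\end{proof}

\begin{remark}\label{rem:fine}
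At a point of type $(n,0)$ we have $t_b>0$, so $(a,t)$ are $C^k$ coordinates near $P$. Lemma~\ref{lem:rect} gives $\p_ay|_t\asymp(a-a_*)^{2n}+(T_*-t)$ for $t\le T_*$. Hence $a$ is a $C^{0,\frac1{2n+1}}$ function of $y$, uniformly in time. By \eqref{grad}, the same is true of $w$, $\p_yz$ and $\p_yS$. For smooth data the pre-shock is a smooth function of $(y-y_*)^{\frac1{2n+1}}$. For data in $W^{2n+2,\infty}$, mollification shows that $U\in W^{2n+2,\infty}$, and the error in \eqref{cusp} is $\OO(|y-y_*|^{\frac2{2n+1}})$, as in~\cite{NSV}.
\end{remark}

\subsection{Prescribing the pre-shock}

\begin{proposition}\label{prop:real}
Let $Y,W,Z\in C^\infty(\R)$, with $Y(s)-s$, $W$ and $Z$ of period $1$. Assume that $Y'\ge0$, that $\min W>\max Z$, and that $\mathcal N=\{Y'=0\}$ is not empty. Assume that $W'<0$ on $\mathcal N$, and that either $Z'<0$ on $\mathcal N$ or $Z$ is constant. Then for any constant entropy there is $V\in\B$ whose pre-shock is traced by the curve $(y,w,z)=(Y,W,Z)$. Its singular set is $Y(\mathcal N)$.
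\end{proposition}

\begin{proof}
We solve backward from the blowup time, which we place at $t=0$. If $Z$ is constant, take the simple wave $w=W(a)$, $y=Y(a)+t(\frac{1+\alpha}2W(a)+\frac{1-\alpha}2Z)$. It has $y_a>0$ for small $t<0$.

Otherwise, on $\{b\le a\}$ set $w=W(a)$ and $z=Z(b)$. This determines $\sigma>0$ and $c$. Solve the linear equation \eqref{teq} with $t=0$ and $t_b=-t_a=Y'/(2\alpha\sigma)$ on the diagonal. The form $dy$ of \S\ref{sec:coords} is closed, and we may take $y=Y$ on the diagonal. By \eqref{munu},
\[
\mu(a,b)=\mu(a,a)+\int_b^a\Big(\frac{-c_a}{2c}\,\nu\Big)(a,b')\,db',\qquad
\nu(a,b)=\nu(b,b)+\int_b^a\Big(\frac{c_b}{2c}\,\mu\Big)(a',b)\,da' .
\]
If $Y(a)=Y(b)$, the data vanish on $[b,a]$, so $t(a,b)=0$ and $y(a,b)=Y(a)$. If $W',Z'<0$ on $[b,a]$, both kernels are positive. Iteration then gives $\mu,\nu\ge0$, with strict inequality when $Y(a)>Y(b)$. Near a diagonal point outside $\mathcal N$ we have $\mu,\nu>0$ by continuity. By compactness, there is $\delta>0$ such that $\mu,\nu>0$ on $\{0<Y(a)-Y(b)\le\delta\}$.

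Choose $T>0$ with $t<-T$ on $\{Y(a)-Y(b)=\delta\}$. On the part of the region where $-T\le t<0$, the pair $(a,t)$ is a coordinate system, and $\p_ay|_t=-2\alpha\sigma t_a>0$. So $(w,z)$ is a smooth periodic function of $(y,t)\in\R\times[-T,0)$, and it solves \eqref{euler}. As $t\to0$, we have $y\to Y(a)$ at fixed $a$, and $y\to Y(b)$ at fixed $b$. The gradient stays bounded near $Y(s)$ exactly when $Y'(s)>0$.
\end{proof}

\section{Stability with respect to concentrated perturbations}\label{sec:stab}

Fix $V\in\B^k$. For $a_0\in\R$ and $\Phi\in C_c^\infty(\R)$, let $\Phi_\eps(y)=\sum_{i\in\ZZ}\Phi\big(\frac{y-a_0-i}\eps\big)$. The perturbation $(\Phi_\eps,\Phi_\eps,0)$ changes $w_0$ and leaves $z_0$ and $S_0$ fixed. We compute its effect by geometric optics, as in~\cite{Lax57}.

\begin{lemma}\label{lem:hf}
Let $\dot t_\eps$ be the derivative of $t[V]$ in the direction $(\Phi_\eps,\Phi_\eps,0)$. There is $\kappa\in C^{k-1}(\D)$, depending only on $V$, such that as $\eps\to0$,
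\[
\|\dot t_\eps-\Phi_\eps(a)\,\kappa\|_{C^j(\D)}\les\eps^{1-j},\qquad 0\le j\le k-1 .
\]
The function $\kappa$ is non-zero at every zero of $t_a$.
\end{lemma}

\begin{proof}
Dots denote derivatives in the given direction. The function $m$ is unchanged, while $\dot\ell=\ell\Phi_\eps/(\alpha\sigma_0)$. Let $\Lambda(\xi)=\int_0^\xi\dot\ell$. By periodicity we may work on a bounded set, where $\|\Lambda\|_{C^j}\les\eps^{1-j}$. Put $\dot X=\ell\dot\xi+\Lambda(\xi)$. Linearizing \eqref{char} gives
\begin{align*}
(\dot X-c\dot t)_b&=c'(t_b\dot q-q_b\dot t), & (\dot u+m\dot q)_b&=m'(\xi_b\dot q-q_b\dot\xi),\\
(\dot X+c\dot t)_a&=-c'(t_a\dot q-q_a\dot t), & (\dot u-m\dot q)_a&=-m'(\xi_a\dot q-q_a\dot\xi).
\end{align*}
So $\bF=(\dot X-c\dot t,\ \dot u+m\dot q)$ and $\bG=(\dot X+c\dot t,\ \dot u-m\dot q)$ satisfy
\[
\bF_b=A_{11}\bF+A_{12}\bG+B_1\Lambda(\xi),\qquad \bG_a=A_{21}\bF+A_{22}\bG+B_2\Lambda(\xi),
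\]
with $C^{k-1}$ coefficients that depend only on $V$. On the diagonal, $\bF=(\Lambda,2\Phi_\eps)$ and $\bG=(\Lambda,0)$.

Let $\bR$ solve $\bR_b=A_{11}\bR$, with $\bR=(0,2)$ on the diagonal. Let
\[
\mathbf H(a,b)=-\int_a^b\Phi_\eps(a')\,(A_{21}\bR)(a',b)\,da',\qquad\text{so that}\qquad\|\mathbf H\|_{C^j}\les\eps^{1-j}.
\]
The pair $(\bF-\Phi_\eps(a)\bR,\ \bG-\mathbf H)$ solves a system with the same matrices $A_{ij}$, whose data and sources are $\OO(\eps^{1-j})$ in $C^j$. By Lemma~\ref{lem:lin}, this pair is $\OO(\eps^{1-j})$ in $C^j$. Since $\dot t=(\bG_1-\bF_1)/(2c)$, the estimate holds with $\kappa=-\bR_1/(2c)$.

Differentiating \eqref{char} in $a$ shows that $(\xi_a,t_a,q_a,u_a)$ solves the linearized system with $\Lambda=0$. For this solution $\bG=0$ and $\bF=2\widetilde\bR$, where $\widetilde\bR=(-ct_a,mq_a)$. Hence $\widetilde\bR_b=A_{11}\widetilde\bR$. The Wronskian $\det(\bR,\widetilde\bR)$ is non-zero on the diagonal, where $t_a\ne0$, and so it is non-zero everywhere. At a zero of $t_a$ it equals $\bR_1mq_a$. Thus $\bR_1\ne0$ there.
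\end{proof}

\begin{proposition}\label{prop:trans}
Let $P_1,\dots,P_J$ be focal points of $V$ over distinct points of $\TT$. Consider the following functions of the data, with the points $P_i$ held fixed and $1\le j\le k-1$:
\[
t(P_i)\ \text{ for all }i,\qquad \p_a^jt(P_i)\ \text{ if }\mu(P_i)=0,\qquad \p_b^jt(P_i)\ \text{ if }\nu(P_i)=0 .
\]
Their differentials at $V$, restricted to $C^\infty(\TT)^3$, are linearly independent.
\end{proposition}

\begin{proof}
Suppose there is a non-trivial linear relation, and let $j\ge0$ be the highest order of differentiation in it. After a reflection, we may assume that it involves $\p_a^jt(P_i)$, where $P_i=(a_i,b_i)$ and $\mu(P_i)=0$. Test the relation on $\eps^j(\Phi_\eps,\Phi_\eps,0)$, with $a_0=a_i$ and $\Phi^{(j)}(0)=1$. The numbers $a_1,\dots,a_J$ are distinct modulo $1$, since their images under $\eta_+$ are. By Lemma~\ref{lem:hf}, the variation of $\p_a^jt(P_i)$ tends to $\kappa(P_i)\ne0$, and every other term tends to $0$. This is a contradiction.
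\end{proof}

\section{Finite-codimension manifolds of initial data}\label{sec:manifolds}

Fix $V_0\in\M^k_\bn$ with $k\ge2N(\bn)+1$. Its focal points are $P_i=(a_i,b_i)$, $1\le i\le J$, with types $(n_i^+,n_i^-)$. Let $Q_i$ be the square of side $2r$ centered at $P_i$, where $r$ is small. By Proposition~\ref{prop:order} and continuity, for $V$ near $V_0$ we have
\begin{equation}\label{top}
-\p_a^{2n_i^++1}t\asymp1,\qquad \p_b^{2n_i^-+1}t\asymp1\qquad\text{on }Q_i .
\end{equation}

\subsection{Locating the first singularity}
We must show that a solution of the jet equations at $P_i$ is really the \emph{first} singularity.

\begin{lemma}\label{lem:near}
As $V\to V_0$, every focal point of $V$ approaches the set $\{P_1,\dots,P_J\}$.
\end{lemma}

\begin{proof}
Let $V_j\to V_0$, and let $P^{j}\to P$ be focal points of $V_j$. Pass to the limit in the triangles $\Delta(P^j)\subset\overline{\Omega(V_j)}$, using Proposition~\ref{prop:ext} and Corollary~\ref{cor:cont}. We find that $U[V_0]$ solves \eqref{wave} on $\Delta(P)$, with $t_a\le0\le t_b$ there. Moreover $t(P)=T_*(V_0)$ and $\mu\nu(P)=0$. In particular $P\notin\Omega(V_0)$. Suppose $P\notin\Gamma(V_0)$. Then $t$ is constant on $\Delta(P)\setminus\Omega(V_0)$, by monotonicity. So $t_b=0$ on the arc of $\Gamma(V_0)$ in the interior of $\Delta(P)$. This is impossible, since $V_0$ has finitely many focal points.
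\end{proof}

Call $P'=(a',b')\in Q_i$ \emph{tame} for $V$ if two conditions hold. First, the Taylor polynomial of $-t_a(\cdot,b')$ at $a'$ of degree $2n_i^+-1$ is a non-negative multiple of an even power of $a-a'$. Second, the same is true of the Taylor polynomial of $t_b(a',\cdot)$ at $b'$ of degree $2n_i^--1$. A condition is void if the corresponding order is $0$.

\begin{lemma}\label{lem:tame}
Let $r$ be small, and let $V$ be close to $V_0$.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item If $P'\in Q_i$ is tame, and $P''\in Q_i$ satisfies $\mu\nu(P'')=0$ and $t(P'')\le t(P')$, then $P''=P'$.
\item Suppose $P_1',\dots,P_J'$ are tame, sufficiently close to $P_1,\dots,P_J$, and have a common value $T'$ of $t$. Suppose $\mu\nu$ vanishes at one of them at least. Then $T_*(V)=T'$, and the focal points of $V$ are exactly those $P_i'$ at which $\mu\nu=0$.
\end{enumerate}
\end{lemma}

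\begin{proof}
(a) By \eqref{top} and Taylor's theorem, $\mu(a,b')\asymp e(a-a')^{2n}+(a-a')^{2n_i^+}$ in $Q_i$, for some $e\ge0$ and $n\ge0$. So $\mu(a,b')>0$ for $a\ne a'$, and $|\int_{a'}^a\mu(\cdot,b')|\les r\mu(a,b')$. In the same way $\nu(a',b)>0$ for $b\ne b'$. Say $\mu(P'')=0$, where $P''=(a'',b'')$. Then $n_i^+\ge1$, so $f\le-\delta_0/2$ on $Q_i$ by \eqref{compress}. Lemma~\ref{lem:rect} gives
\[
0=\mu(P'')\ge(1-Cr)\,\mu(a'',b')+\tfrac{\delta_0}4\big(t(P')-t(P'')\big).
\]
Hence $a''=a'$ and $t(P'')=t(P')$. Since $t(a',\cdot)$ is strictly increasing, $b''=b'$.

(b) The point $(a_i,b_i-r)$ lies in $\Omega(V_0)$, because $\Gamma(V_0)$ contains no vertical segment. So $(a_i',b_i-r)\in\Omega(V)$. On the vertical segment from this point to $P_i'$, the function $t$ strictly increases to $T'$. If $\mu\nu(P_i')=0$, then $P_i'\notin\Omega(V)$, so this segment meets $\Gamma(V)$. Thus $T_*(V)\le T'$. By Lemma~\ref{lem:near} and (a), every focal point of $V$ is one of the $P_i'$. As focal points exist, $T_*(V)=T'$. Each of the segments then reaches the time $T_*(V)$ exactly at $P_i'$, so $P_i'\in\Gamma(V)$ for all $i$.
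\end{proof}

\subsection{An implicit function theorem argument}

\begin{proposition}\label{prop:manifold}
Let $k<\infty$. Near $V_0$, the set $\M_\bn^k$ is the zero set of a $C^{k-2N(\bn)}$ map into $\R^{d(\bn)}$, whose differential is onto already on $C^\infty(\TT)^3$.
\end{proposition}

\begin{proof}
For $(V,P_1',\dots,P_J')$ near $(V_0,P_1,\dots,P_J)$, consider the equations
\begin{equation}\label{system}
\p_a^jt(P_i')=0\quad(1\le j\le2n_i^+),\qquad \p_b^jt(P_i')=0\quad(1\le j\le2n_i^-),\qquad t(P_i')=t(P_1')\quad(i\ge2).
\end{equation}
There are $d(\bn)+2J$ of them, and they are of class $C^{k-2N(\bn)}$ by Proposition~\ref{prop:ext}. If they hold, then $V\in\M_\bn^k$, by Lemma~\ref{lem:tame}(b), \eqref{top} and Proposition~\ref{prop:order}.

Conversely, let $V\in\M^k_\bn$ be near $V_0$. Each focal point of $V$ is near some $P_i$. By \eqref{top}, its type is at most $(n_i^+,n_i^-)$ in each component. If the types agree, the point is tame, and so by Lemma~\ref{lem:tame}(a) it is the only focal point in $Q_i$. The focal points of $V$ with the largest value of $n^++n^-$ therefore fill, one each, all the squares with that value. Repeating this for decreasing values of $n^++n^-$, we find in each $Q_i$ exactly one focal point, of the same type as $P_i$. So \eqref{system} holds.

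We now eliminate each $P_i'$ by two of the equations. For type $(n,0)$, use $t_a=\p_a^{2n}t=0$. At $P_i$ we have $t_{aa}=0$, $t_{ab}=-ft_b/\sqrt c\ne0$ and $\p_a^{2n+1}t\ne0$, so the Jacobian in $P_i'$ is invertible. Type $(0,n)$ is symmetric. For type $(n^+,n^-)$ with $n^\pm\ge1$, use $\p_a^{2n^+}t=\p_b^{2n^-}t=0$. Here $\nu(P_i)=0$, so \eqref{munu} gives $\nu(a,b_i)=\OO(|a-a_i|^{2n^++1})$. Thus $\p_b\p_a^{2n^+}t(P_i)=0$, and the Jacobian is triangular, with non-zero diagonal by \eqref{top}.

Solving for $P_i'=P_i'(V)$ leaves $d(\bn)$ equations for $V$. By Proposition~\ref{prop:trans}, there are smooth directions that annihilate the differentials of the $2J$ eliminated equations, and give arbitrary values to the others. In these directions the points $P_i'(V)$ are stationary. So the differential of the remaining equations is onto.
\end{proof}

Write $\bn'\preceq\bn$ if the configuration $\bn'$ arises from $\bn$ by lowering some entries and deleting any pairs that become $(0,0)$.

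\begin{proposition}\label{prop:adj}
If $\bn'\preceq\bn$, then $\M_\bn\subset\overline{\M_{\bn'}}$. Moreover, $N(V)\le N(V_0)$ for all smooth $V$ near $V_0\in\M_\bn$.
\end{proposition}

\begin{proof}
Keep the points $P_i$ fixed. By Proposition~\ref{prop:trans} and the inverse function theorem, a perturbation in a finite-dimensional space of smooth functions produces any small change in the numbers $t(P_i)$ and in the Taylor polynomials in the definition of tameness. Keep $t(P_i)=T_*(V_0)$. For each entry that is lowered to $n'$, replace the zero polynomial by the monomial of degree $2n'$ with a small coefficient $e>0$. The perturbed datum lies in $\M_{\bn'}$, by Lemma~\ref{lem:tame}(b) and Proposition~\ref{prop:order}. It tends to $V_0$ as $e\to0$.

For the second claim, Lemma~\ref{lem:near} and \eqref{top} show that $V$ has no flat point, and that all its orders are at most $N(\bn)$.
\end{proof}

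\section{The infinitely unstable limit}\label{sec:infinite}

\begin{proposition}\label{prop:closure}
For every $n\ge1$ we have $\M_\infty\subset\overline{\M_n}$.
\end{proposition}

\begin{proof}
Let $V\in\M_\infty$. After a reflection, $V$ has a flat point $P=(a_*,b_*)$ of the forward family. Fix an integer $M\ge4n+6$, and put $h=\eps^M$ and $s=(a-a_*)/\eps$. We construct $V_\eps\in\M_n$ with $V_\eps\to V$ in $C^M$. Since $M$ is arbitrary, this suffices.

\emph{Step 1: the unperturbed solution.} Define $P_\eps=(a_*,b_\eps)\in\Omega$ by $t(P_\eps)=T_*-h$. Then $P_\eps\to P$. By \eqref{teq} and induction, $\p_b\p_a^jt$ is a linear combination of $t_b,\p_at,\dots,\p_a^jt$ with bounded coefficients. All $\p_a^jt$ with $j\ge1$ vanish at $P$, and $\int_{b_\eps}^{b_*}|t_b(a_*,b)|\,db=h$. So Gr\"onwall's inequality gives $\p_a^jt(P_\eps)=\OO(h)$ for each $j\ge1$. By \eqref{munu},
\[
-t_a(P_\eps)=(\omega+o(1))\,h,\qquad \omega=-f(P)/\sqrt{c(P)}>0 .
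\]
A Taylor expansion of order $M$ in $a$ now yields, for bounded $s$,
\begin{equation}\label{back}
\p_a^jt(a,b_\eps)=\p_a^jt(P_\eps)+\OO(\eps h),\qquad j\ge0 .
\end{equation}

\emph{Step 2: the perturbation.} Choose $\phi,\phi_0,\dots,\phi_{2n-1}\in C_c^\infty((-R,R))$ with mean zero, as follows. Near $s=0$ we require $\phi=1-s^{2n}$ and $\phi_j=s^j/j!$, and for $s\neq0$ we require $\phi<1$. For $\lambda\in\R^{2n}$ with $|\lambda|\le1$, define $\Phi\in C_c^\infty((-R,R))$ by
\[
\kappa(P)\,\Phi'=\omega\Big(\phi+\sum_j\lambda_j\phi_j\Big).
\]
This is possible because $\kappa(P)\ne0$. Let $V_\eps=V+\eps h(\Phi_\eps,\Phi_\eps,0)$, with $a_0=a_*$. Then $V_\eps\to V$ in $C^M$, and $\|V_\eps-V\|^2_{C^{2n+3}}\les h\eps^2$. The map $V\mapsto t[V]$ is of class $C^2$ from $C^{2n+3}$ to $C^{2n+1}$. So Lemma~\ref{lem:hf} shows that $t^\eps=t[V_\eps]$ satisfies
\begin{equation}\label{pert}
\|t^\eps-t-\eps h\,\Phi_\eps(a)\kappa\|_{C^j(\D)}\les h\eps^{2-j},\qquad 0\le j\le2n+1,
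\end{equation}
uniformly in $\lambda$. Combining this with Step~1, we get
\[
-(\omega h)^{-1}\,t^\eps_a(a_*+\eps s,b_\eps)=1-\phi(s)-\sum_j\lambda_j\phi_j(s)+o(1)\qquad\text{in }C^{2n}([-R,R]).
\]
For $j<2n$, the $j$-th derivative of the right side at $s=0$ is $-\lambda_j+o(1)$, and it is continuous in $\lambda$. By Brouwer's theorem there is $\lambda=o(1)$ for which these $2n$ derivatives vanish. With this choice,
\begin{equation}\label{model}
-t_a^\eps(a,b_\eps)\asymp h\,s^{2n}\qquad\text{for }0<|s|\le R .
\end{equation}

\emph{Step 3: nothing else focuses first.} Let $T_\eps=t^\eps(P_\eps)=T_*-h+\OO(\eps h)$, and let $\Omega_1=\Omega(V)\cap\{t\le T_*-h/2\}$. By \eqref{lower} and \eqref{pert}, $t_b^\eps>0$ on $\Omega_1$. We claim that $P_\eps$ is the only zero of $t_a^\eps$ in $\Omega_1\cap\{t^\eps\le T_\eps\}$.

Let $(a,b)$ be such a zero. By \eqref{lower} and \eqref{pert}, we must have $|s|\le R$ (after a translation) and $T_*-t(a,b)\les h$. By flatness $t(a,b_*)=T_*+o(h)$, so $b<b_*$. Every limit of such zeros as $\eps\to0$ thus lies on $\Gamma\cap\{a=a_*,\ b\le b_*\}=\{P\}$. By \eqref{back}, the horizontal segment from $P_\eps$ to $(a,b_\eps)$ stays in $\Omega_1$. So the vertical segment from $(a,b_\eps)$ to $(a,b)$ lies in $\Omega_1$ and is close to $P$. On it, $t^\eps_b>0$ and $-f^\eps\asymp1$. Hence \eqref{munu} gives, for some $\bar f\asymp1$,
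\[
0=\mu^\eps(a,b)=\mu^\eps(a,b_\eps)+\bar f\,\big(t^\eps(a,b_\eps)-T_\eps\big)+\bar f\,\big(T_\eps-t^\eps(a,b)\big).
\]
By \eqref{model}, the first term is comparable to $hs^{2n}$, and the second is $\OO(\eps hs^{2n})$. The third is non-negative. Therefore $s=0$ and $t^\eps(a,b)=T_\eps$, which proves the claim.

Now $P_\eps\notin\Omega(V_\eps)$, and $t^\eps$ increases along the vertical segment from the diagonal to $P_\eps$. So $T_*(V_\eps)\le T_\eps$. On the level set $\{t=T_*-h/2\}$ bounding $\Omega_1$ we have $t^\eps>T_\eps$. Hence $\overline{\Omega(V_\eps)}\subset\Omega_1\cap\{t^\eps\le T_\eps\}$, and $P_\eps$ is the only focal point of $V_\eps$. Its type is $(n,0)$, by \eqref{model} and Proposition~\ref{prop:order}.
\end{proof}

\begin{proposition}\label{prop:infcodim}
Let $d\ge0$, and let $\mathcal F:\R^d\to C^\infty(\TT)^3$ be of class $C^1$. The set of $V'\in C^\infty(\TT)^3$ for which the family $\mathcal F+V'$ meets $\M_\infty$ is meager.
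\end{proposition}

\begin{proof}
Consider a triple $(\theta,V',P)$ such that $P$ is a flat point of $\mathcal F(\theta)+V'$, say of the forward family. By Proposition~\ref{prop:trans}, there is a space $E\subset C^\infty(\TT)^3$ of dimension $d+3$ on which the differential of $(\p_a^jt(P))_{j=1}^{d+3}$ is invertible. Near the given triple, the vanishing of these $d+3$ quantities therefore determines $V'$, within each translate of $E$, as a $C^1$ function of $(\theta,P)\in\R^{d+2}$. So the corresponding $V'$ meet each translate of $E$ in a null set. Restricting $(\theta,P)$ to a compact neighborhood, and $V'$ to a closed one, we obtain a closed nowhere dense set of $V'$. The space of triples is separable and metrizable, so countably many such neighborhoods cover all the triples considered. Corollary~\ref{cor:flat} concludes the proof.
\end{proof}

\section{The classification theorem}\label{sec:thm}

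\begin{theorem}[\bf Classification of first singularities]\label{thm:main}
Let $\gamma>1$ and $3\le k\le\infty$.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item The set $\B^k$ is open in $C^k(\TT)^3$. The blowup time is continuous on it. The pre-shock has bounded variation and depends continuously on the datum in $L^1(\TT)$.
\item Every jump of a pre-shock satisfies \eqref{jump}. Conversely, any two distinct states satisfying \eqref{jump} form a jump in the pre-shock of some $V\in\B$.
\item For $V\in\B$, both $w$ and $z$ have an order at every continuity point of the pre-shock. The datum lies in $\M_\infty$ if and only if there is a jump or a point of order $\infty$. This never happens for analytic data.
\item For every configuration $\bn$, the set $\M_\bn$ is non-empty. If $2N(\bn)+1\le k<\infty$, then $\M^k_\bn$ is an embedded submanifold of $C^k(\TT)^3$, of class $C^{k-2N(\bn)}$ and codimension $d(\bn)$.
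\item The set $\M_\infty$ has infinite codimension, in the sense of Proposition~\ref{prop:infcodim}.
\item If $\bn'\preceq\bn$, then $\M_\bn\subset\overline{\M_{\bn'}}$. For every $n\ge1$ we have $\B\cap\overline{\M_n}=\{V\in\B:N(V)\ge n\}$.
\item The set $\M^k_{\{(1,0)\}}\cup\M^k_{\{(0,1)\}}$ is open and dense in $\B^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (i) is Corollary~\ref{cor:cont}. Item (iii) is Proposition~\ref{prop:order} together with Corollary~\ref{cor:flat}, and (v) is Proposition~\ref{prop:infcodim}.

The first half of (ii) is Proposition~\ref{prop:jump}. For the converse, we may assume after a reflection that $w_L>w_R$. Apply Proposition~\ref{prop:real} with $\mathcal N=[0,\frac12]+\ZZ$. Let $W$ decrease from $w_L$ to $w_R$ on $[0,\frac12]$. Let $Z$ decrease from $z_L$ to $z_R$ on the same interval, or be constant if $z_L=z_R$. Since $w_R>z_L$, we can arrange that $\min W>\max Z$.

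The manifold structure in (iv) is Proposition~\ref{prop:manifold}. For non-emptiness, let $\bn$ have $J$ pairs and let $N=N(\bn)$. Apply Proposition~\ref{prop:real} with a function $Y'$ that has exactly $J$ zeros per period, each of order $2N$, and with $W',Z'<0$ at these zeros. The resulting datum has $J$ singular points, all of type $(N,N)$. By Proposition~\ref{prop:adj}, it lies in $\overline{\M_\bn}$.

The first half of (vi) is Proposition~\ref{prop:adj}. If $n\le N(V)<\infty$, it gives $V\in\overline{\M_n}$. If $N(V)=\infty$, the same conclusion is Proposition~\ref{prop:closure}. If $N(V)<n$, the last claim of Proposition~\ref{prop:adj} gives $V\notin\overline{\M_n}$.

In (vii), openness is the case $d(\bn)=0$ of (iv). Density follows from (vi) with $n=1$, since $\B$ is dense in the open set $\B^k$.
\end{proof}

Theorem~\ref{thm:short} is contained in Theorem~\ref{thm:main}.

\appendix
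\section{A linear estimate}

\begin{lemma}\label{lem:lin}
Let $j\ge0$. On a triangle $\Delta(P)$, consider the system
\[
\bF_b=A_{11}\bF+A_{12}\bG+H_1,\qquad \bG_a=A_{21}\bF+A_{22}\bG+H_2,
\]
with $C^j$ coefficients and sources, and with $C^j$ data on the diagonal. It has a unique $C^j$ solution, and
\[
\|(\bF,\bG)\|_{C^j}\le C\big(\|\mathrm{data}\|_{C^j}+\|(H_1,H_2)\|_{C^j}\big).
\]
The constant depends only on $j$, the size of the triangle, and the $C^j$ norms of the coefficients.
\end{lemma}

\begin{proof}
Integrate the first equation in $b$, and the second in $a$, starting from the diagonal. In the supremum norm with weight $e^{-\lambda(b-a)}$, both integration operators have norm at most $\lambda^{-1}$. For large $\lambda$ this settles the case $j=0$. For $j\ge1$, the equations express all derivatives of order $j$, other than $\p_a^j\bF$ and $\p_b^j\bG$, through derivatives of lower order and the sources. The same is true of the values of these two on the diagonal, given the data. They solve a system of the original form whose sources have already been estimated. Induction on $j$, with smooth approximation, finishes the proof.
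\end{proof}

A linear wave equation for $U$ takes this form with $\bF=(U,U_a)$ and $\bG=U_b$.

\begin{thebibliography}{99}

\bibitem{ACG} J.~Anderson, S.~Chaturvedi, and C.~Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure}, arXiv:2506.17148.

\bibitem{Ang} S.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).

\bibitem{BC} A.~Bressan and G.~Chen, \emph{Generic regularity of conservative solutions to a nonlinear wave equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{BI} T.~Buckmaster and S.~Iyer, \emph{Formation of unstable shocks for 2D isentropic compressible Euler}, Comm. Math. Phys. 389 (2022).

\bibitem{BSV} T.~Buckmaster, S.~Shkoller, and V.~Vicol, \emph{Formation of shocks for 2D isentropic compressible Euler}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{Chen11} G.~Chen, \emph{Formation of singularity and smooth wave propagation for the non-isentropic compressible Euler equations}, J. Hyperbolic Differ. Equ. 8 (2011).

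\bibitem{Chen17} G.~Chen, \emph{Optimal time-dependent lower bound on density for classical solutions of 1-D compressible Euler equations}, Indiana Univ. Math. J. 66 (2017).

\bibitem{CHS} G.~Chen, Y.~Hu, and Y.~Shen, \emph{Structurally stable singularities and Lipschitz stable optimal transport metrics for the compressible Euler equations}, arXiv:2609.13943.

\bibitem{CYZ} G.~Chen, R.~Young, and Q.~Zhang, \emph{Shock formation in the compressible Euler equations and related systems}, J. Hyperbolic Differ. Equ. 10 (2013).

\bibitem{CF} R.~Courant and K.~O.~Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, 1948.

\bibitem{Hor} L.~H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{Kong} D.-X.~Kong, \emph{Formation and propagation of singularities for $2\times2$ quasilinear hyperbolic systems}, Trans. Amer. Math. Soc. 354 (2002), 3155--3179.

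\bibitem{KO} B.~G.~Konopelchenko and G.~Ortenzi, \emph{On the fine structure and hierarchy of gradient catastrophes for multidimensional homogeneous Euler equation}, arXiv:2210.03939.

\bibitem{Lax57} P.~D.~Lax, \emph{Asymptotic solutions of oscillatory initial value problems}, Duke Math. J. 24 (1957).

\bibitem{Lax64} P.~D.~Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964).

\bibitem{Lebaud} M.-P.~Lebaud, \emph{Description de la formation d'un choc dans le $p$-syst\`eme}, J. Math. Pures Appl. 73 (1994).

\bibitem{Majda} A.~Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{NSV} I.~Neal, S.~Shkoller, and V.~Vicol, \emph{Gradient catastrophes and an infinite hierarchy of H\"older cusp-singularities for 1D Euler}, arXiv:2412.21040.

\bibitem{Rak} A.~Kh.~Rakhimov, \emph{Singularities of Riemann invariants}, Funktsional. Anal. i Prilozhen. 27 (1993), no.~1, 46--59.

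\bibitem{TY} B.~Temple and R.~Young, \emph{The nonlinear theory of sound}, arXiv:2305.15623.

\bibitem{YZ} H.~Yin and L.~Zhu, \emph{The shock formation and optimal regularities of the resulting shock curves for 1-D scalar conservation laws}, arXiv:2103.07837.

\end{thebibliography}

\end{document}
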